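\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\ep{\varepsilon}
\def\vt{\vartheta}
\def\pd{\partial}
\def\lv{\langle v\rangle}
\def\cD{\mathcal D}
\def\cL{\mathcal L}
\def\cK{\mathcal K}
\def\cR{\mathcal R}
\def\cS{\mathcal S}
\def\cB{\mathcal B}
\def\cA{\mathcal A}
\def\DD{\mathbb D}
\def\ms{\mu_\sharp}
\def\ww{\mathfrak w}
\def\loc{{\rm loc}}

\begin{document}

\title{Exponential approach to a supersonic terminal velocity\\ for a ball in a Boltzmann gas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a ball driven by a constant force through a gas that obeys the nonlinear hard-sphere Boltzmann equation, with diffuse reflection on the ball. The ball is heavy and small compared with the mean free path. Neither the force nor the initial velocity is assumed to be small. We show that the coupled problem has a time-global solution, whose velocity follows the free molecular drag law uniformly in time. If the terminal velocity given by that law is supersonic, we prove that the ball and the gas converge exponentially fast to a steady motion. In a collisionless gas the approach is known to be only algebraic.
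\end{abstract}

\begin{description}
\item[{\it Keywords:}] Boltzmann equation, viscous friction, moving boundary, supersonic flow, stationary solution, asymptotic stability
\item[{\it 2020 Mathematics Subject Classification:}] 35Q20; 35B35; 35B40; 35R37; 76P05
\end{description}

\section{Introduction}

A ball of radius $\ep$ and mass $m$, pulled through a rarefied gas along the $x_1$-axis by a constant force $\ep^2E$, is described by the system
\begin{subequations}\label{P}
\begin{align}
&\pd_tF+w\cdot\nabla_xF=Q(F,F), &&t>0,\ x\in\Omega:=\{|x|>\ep\},\ v\in\R^3,\label{P1}\\
&F=\cR F:=M_b(w)\,j[F], &&|x|=\ep,\ w\cdot n>0,\label{P2}\\
&mV'=\ep^2E-\int_{|x|=\ep}\int_{\R^3}v_1(w\cdot n)F\,dv\,dS,\label{P3}\\
&F(0,x,v)=M(v),\qquad V(0)=V_0.\label{P4}
\end{align}
\end{subequations}
The unknowns are the distribution function $F(t,x,v)$ and the velocity $V(t)e_1$ of the ball. The position $x$ is measured from the center of the ball, and $v$ in the rest frame of the undisturbed gas. We have set $w:=v-V(t)e_1$, $n:=x/|x|$, and
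\[
M(v):=\frac{e^{-|v|^2/2}}{(2\pi)^{3/2}},\qquad M_b(w):=\frac{e^{-|w|^2/2}}{2\pi},\qquad j[F]:=\int_{\R^3}(w\cdot n)_-F\,dv,
\]
where $s_\pm:=\max\{\pm s,0\}$. The collision operator is $Q(F,G)=Q^+(F,G)-F\nu[G]$, where
\[
Q^+(F,G):=\frac1{4\pi}\int_{\R^3}\!\int_{\mathbb S^2}|v-v_*|F(v')G(v_*')\,d\sigma\,dv_*,\qquad \nu[G]:=\int_{\R^3}|v-v_*|G(v_*)\,dv_*,
\]
and $v',v_*'=\frac{v+v_*}2\pm\frac{|v-v_*|}2\sigma$. The unit of length is the mean free path, so $1/\ep$ is the Knudsen number.

If every molecule reaching the ball came directly from the Maxwellian $M$, the drag would be $\ep^2D_0(V)$, where
\begin{equation}\label{D0}
D_0(u):=\pi\int_{\R^3}(u-v_1)\Big(|v-ue_1|+\frac{\sqrt{2\pi}}3\Big)M\,dv .
\end{equation}
This is the free molecular drag law, whose linearization at $u=0$ is Epstein's formula \cite{Ep}. The function $D_0$ is smooth and $D_0'\ge\pi\sqrt{2\pi}/3$. Hence the solution of
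\begin{equation}\label{ode}
m(V^0)'=\ep^2\big(E-D_0(V^0)\big),\qquad V^0(0)=V_0,
\end{equation}
tends exponentially fast to the unique root $u_0$ of $D_0(u_0)=E$. Our convergence result assumes the supersonic condition
\begin{equation}\label{super}
u_0>c_s:=\sqrt{5/3}.
\end{equation}

The law \eqref{ode} ignores the fact that the gas remembers the past motion of the body. Caprino, Marchioro and Pulvirenti \cite{CMP} discovered that this memory destroys the exponential behavior in a collisionless gas. For specular reflection in $d$ dimensions and $V_0$ slightly below the terminal velocity, the velocity converges like $t^{-d-2}$. Aoki, Cavallaro, Marchioro and Pulvirenti \cite{ACMP} obtained $t^{-d-1}$ for diffuse reflection, and Chen and Strauss \cite{CS} treated more general reflection laws. See also the monograph \cite{BCM}.

It is natural to ask whether collisions between molecules restore the exponential law. Koike \cite{Ko} showed that this can happen in a special Lorentz gas, a linear model in which the molecules collide with a fixed background. True collisions, however, conserve mass, momentum and energy, and so they create slowly decaying fluid modes. Indeed, the BGK computations of Tsuji and Aoki \cite{TA} show an algebraic decay for a plate coming to rest. A free boundary problem for the Boltzmann equation is studied in the recent preprint \cite{CDL}. We know of no result on the approach to a nonzero terminal velocity in a Boltzmann gas. For a fixed obstacle, Ukai and Asano \cite{UA1,UA2} proved the existence and stability of slow steady flows, and Esposito, Guo and Marra \cite{EGM} studied their hydrodynamic limit.

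In this paper we answer the question affirmatively for a small heavy ball under \eqref{super}. The mechanism comes from the work of Li, Suzuki and Zhang \cite{LSZ} on supersonic outflow for the compressible Navier--Stokes equations. When the flow is supersonic, a weight growing exponentially upstream makes the evolution contractive, and a stationary solution is obtained as the limit of a bounded time-global solution. Earlier forms of this idea appear in \cite{Va,SZ} and, for kinetic half-space problems, in \cite{UYY,SSZ}. In our problem it says that the ball outruns all the fluid modes that carry the memory.

\subsection{Notations}
We write $\lv:=(1+|v|^2)^{1/2}$, $\nu:=\nu[M]$, $\cD:=\pd_t+w\cdot\nabla_x$, and
\[
\cL_Gh:=2Q^+(G,h)-G\nu[h]-\nu[G]h,\qquad \cL:=\cL_M,\qquad \cK h:=\cL h+\nu h.
\]
Both $Q^+(G,h)$ and $\cL_Gh$ are symmetric in $(G,h)$, and $Q(F,F)-Q(\tilde F,\tilde F)=\cL_{(F+\tilde F)/2}(F-\tilde F)$. We use the parameters and weights
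\[
\delta:=\ep^{1/4},\quad \vt:=\ep^{1/6},\quad \mu:=e^{-3|v|^2/8},\quad \ms:=\Big(\frac{\lv}{|v_2|}\Big)^{1/4}\mu,\quad b(x):=\min\Big\{1,\frac\ep{|x|}\Big\}.
\]
A \emph{slab of width $\ell$} is a set $\{v\,;\,|v\cdot\zeta-s|\le\ell\lv\}$ with $|\zeta|=1$ and $s\in\R$. Thus $\R^3$ is a slab of width $1$.

We fix a bound $U>1$ for the speed of the ball. We choose $\nu_0>0$ so that $\int_\Pi|v-v_*|M(v_*)\,dv_*\ge3\nu_0\lv$ for every half-space $\Pi$ whose boundary meets $\{|v_*|\le U\}$. The constants $c$, $C$ and those implied by $\lesssim$ depend on $U$ and, in the supersonic case, on $u_0$ and the number $\varrho$ in Theorem \ref{th2}. They do not depend on $\ep$, $m$ or time.

Suppose that $F$ and $\cD F$ are bounded, locally in $(t,v)$, on $\{|x|>r\}$, and that $V$ is Lipschitz. Then $F$ is Lipschitz along almost every characteristic, and it has a \emph{strong trace}: $F(t,x+sn,v)$ converges in $L^1_\loc(dt\,dS\,dv)$ as $s\downarrow0$. This is seen by straightening the characteristics near the points where $w\cdot n\ne0$; cf.\ \cite{Mi}. Boundary values are understood in this sense.

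\subsection{Main results}
By a \emph{solution} of \eqref{P} we mean a pair $(F,V)$ that satisfies the equations in the sense of distributions and traces, with $|V|\le U$, $|V'|\le\ep$, and $0\le F\le C_T\mu$ on every bounded interval $[0,T]$.

\begin{theorem}\label{th1}
There exist $\ep_0,m_0>0$ depending only on $U$ such that the following holds. If $|V_0|,|u_0|\le U-1$, $\ep\le\ep_0$ and $m\ge m_0\ep$, then \eqref{P} has a time-global solution. Every solution satisfies
\[
0\le F\le C\mu,\qquad \sup_{t\ge0}|V(t)-V^0(t)|\le C\ep^{1/4}.
\]
\end{theorem}

\begin{theorem}\label{th2}
Let $|V_0|,|u_0|\le U-1$, let \eqref{super} hold, and let $0<\varrho<1$. There exist $\beta,\ep_0,m_0>0$ depending only on $U$, $u_0$ and $\varrho$ such that the following holds if $\ep\le\ep_0$ and $m\ge m_0\ep$. The system \eqref{P1}--\eqref{P3} has a stationary solution $(F^s,V_\infty)$, independent of $m$ and $V_0$, with
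\[
|V_\infty-u_0|\le C\ep^{1/4},\qquad 0\le F^s\le C\mu,\qquad F^s-M\in L^1_vL^4_x .
\]
Every solution of \eqref{P} satisfies, for some constant $C_0$ and all $t\ge0$,
\begin{equation}\label{main}
|V(t)-V_\infty|+\iint_{\Omega\times\R^3}e^{\beta x_1+|v|^2/8}|F(t)-F^s|\,dx\,dv\le C_0e^{-\lambda t},\qquad \lambda:=\varrho\,\frac{\ep^2D_0'(u_0)}m .
\end{equation}
\end{theorem}

\begin{remark}
The ball may start from rest and cross the speed of sound. The exponent $\lambda$ is an arbitrary fraction of the one predicted by \eqref{ode}. The gas is not close to a Maxwellian near the ball, where $F-M$ is of order one. By Lemma \ref{finite}, $F$ is invariant under rotations and reflections that fix the axis, so no lateral force or torque arises.
\end{remark}

\begin{remark}
The condition $m\ge m_0\ep$ says that the ratio of the density of the ball to that of the gas is at least a constant times the square of the Knudsen number. We do not treat lighter or larger balls, and we do not prove convergence when $|u_0|\le c_s$. As in \cite{CMP}, the coupled problem is solved by Schauder's theorem and its uniqueness is not asserted. The estimates above hold for every solution.
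\end{remark}

Three difficulties arise beyond \cite{LSZ}. First, the weight $e^{\beta x_1}$ gives no control of the wake, which the ball feeds for all time. We bound the wake in the critical space $L^{3,\infty}$, for any motion of the ball. Such spaces were used for forced flows by Yamazaki \cite{Ya} and, for the Boltzmann equation, by Duan and Ni \cite{DN}. The part of $F$ near the ball is split off in the spirit of Caflisch \cite{Ca}. Secondly, $F$ is discontinuous along the shadow of the ball, and this shadow moves with $V$. We therefore prove the weighted contraction in $L^1$, where measures are allowed as sources. Thirdly, we need the stationary solutions to be of bounded variation (see \cite{GKTT} for BV estimates in bounded domains). We deduce this from the contraction itself, since rotating a stationary solution amounts to changing the direction of motion.

Section \ref{S2} reformulates the problem, and Section \ref{S3} solves it for a prescribed motion. The weighted estimate is proved in Section \ref{S4}, and is used in Section \ref{S5} to construct and study the stationary solutions. Theorems \ref{th1} and \ref{th2} are proved in Section \ref{S6}. Appendix \ref{SA} treats the linearized equation in the whole space, and Appendix \ref{SB} contains the basic inequalities for the collision operator.

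\section{Reformulation}\label{S2}

Under \eqref{P2} there is no mass flux through the sphere, so $v_1$ may be replaced by $w_1$ in \eqref{P3}. Since $\int w(w\cdot n)_+M_b\,dw=\sqrt{\pi/2}\,n$, the equation \eqref{P3} becomes
\begin{equation}\label{drag}
mV'=\ep^2E-\DD(F,V),\qquad \DD(F,V):=\int_{|x|=\ep}\int_{\R^3}\big(\sqrt{\pi/2}\,n_1-w_1\big)(w\cdot n)_-F\,dv\,dS .
\end{equation}
The identities $\int_{\mathbb S^2}(w\cdot n)_-dn=\pi|w|$ and $\int_{\mathbb S^2}n(w\cdot n)_-dn=-\frac{2\pi}3w$ give $\DD(M,V)=\ep^2D_0(V)$.

Now let $V$ be a prescribed function with
\begin{equation}\label{V}
|V|\le U,\qquad |V'|\le\ep .
\end{equation}
The backward characteristic from $(t,x,v)$ is $x(\tau):=x-\tau v+e_1\int_{t-\tau}^tV\,ds$, $0\le\tau\le t$. Let $t_b$ be the infimum of those $\tau>0$ for which $|x(\tau)|<\ep$, with $t_b=\infty$ if there are none. We set $\Sigma_{t,x}:=\{v\,;\,t_b<\infty\}$.

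\begin{lemma}\label{geo}
For $|x|\ge\ep$, the set $\Sigma_{t,x}$ lies in a slab of width $Cb(x)$. The set $\Sigma_{t,x}\cap\{w\cdot x<0\}$ lies in the union of two slabs of width $C\sqrt\ep$.
\end{lemma}
\begin{proof}
For the first claim we may assume $|x|\ge2\ep$. Take a unit vector $\zeta$ orthogonal to $e_1$ and $x$. If $v\in\Sigma_{t,x}$, then $t_b|v\cdot\zeta|\le\ep$ and $|x|/2\le t_b(|v|+U)$. Hence $|v\cdot\zeta|\le2b(x)(|v|+U)$.

This also gives the second claim for $|x|\ge1$. Let $|x|\le1$ and $w\cdot n<0$. Then $n\cdot x(\tau)\ge|x|+\tau|w\cdot n|-\ep\tau^2/2$, so $t_b\ge2|w\cdot n|/\ep$. If $v\in\Sigma_{t,x}$, we also have $t_b|v_2|\le2$. Thus $|w\cdot n||v_2|\le\ep$, and one of the two factors is at most $\sqrt\ep$.
\end{proof}

We look for the distribution function in the form
\[
F=M+p+g+q,\qquad q=\sqrt M f,
\]
where $p,g,q$ vanish at $t=0$ and solve
\begin{subequations}\label{sys}
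\begin{align}
&\cD p+\nu[F]p=0\ \text{ in }\Omega, &&p=\cR F-M-q\ \text{ for }|x|=\ep,\ w\cdot n\ge0,\label{sp}\\
&\cD g+\nu[F]g=S_g\ \text{ in }\Omega, &&g=0\ \text{ for }|x|=\ep,\ w\cdot n\ge0,\label{sg}\\
&\cD q-\cL q=\cK g+Q(q,q)\ \text{ in }\R^3.\label{sq}
\end{align}
\end{subequations}
Here $g$ is extended by zero inside the ball, and
\[
S_g:=Q^+(2M+2q+2g+p,\,p)-(M+q)\nu[p]+Q^+(2q+g,\,g)-q\nu[g].
\]
Adding the three equations gives \eqref{P1} and \eqref{P2}. We interpret \eqref{sys} in the integral form along characteristics, for Borel functions and at every point with $v_2\ne0$. In particular, $p$ vanishes for $v\notin\Sigma_{t,x}$.

\section{Time-global solvability for a prescribed motion}\label{S3}

\begin{proposition}\label{global}
Let $\ep$ be small and let $V$ satisfy \eqref{V}. Then \eqref{P1}--\eqref{P2} has a time-global solution $F=F_V$ with $F(0)=M$, and
\begin{gather}
0\le F\lesssim\mu,\qquad \nu[F]\ge\nu_0\lv,\qquad \|F(t)-M\|_{L^1_vL^4_x}\lesssim1,\label{g1}\\
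\int_{\R^3}e^{|v|^2/3}|F-M|\,dv\lesssim\delta\quad\text{for }|x|\ge\sqrt\ep/2,\label{g2}\\
|\DD(F,V)-\ep^2D_0(V)|\lesssim\ep^2\delta .\label{g3}
\end{gather}
\end{proposition}

\begin{proof}
Let $\kappa:=\nu_0/(2+2U)$, and let $X:=[L^\infty\cap L^{3,\infty}]$ be the space of Appendix \ref{SA} with $\theta=1/8$. Then $|q|\le\|f\|_X\,\mu$. Denote by $\cA$ the set of triples $(p,g,f)$ on $t\ge0$ such that $p=0$ for $v\notin\Sigma_{t,x}$ and
\[
|p|\le A_1\mu e^{-\kappa|x|},\quad p\ge-M-A_3\delta\mu,\quad |g|\le A_2\delta\ms e^{-\kappa|x|},\quad \|f(t)\|_X\le A_3\delta .
\]
We choose $A_1,A_2,A_3$ large in this order, and then $\ep$ small. Given a triple in $\cA$, we insert it into $\nu[F]$, the boundary value and the right hand sides of \eqref{sys}. The solution of the resulting linear problems is denoted by $(p',g',f')$.

\emph{Step 1: damping and transport.} By Lemmas \ref{geo} and \ref{coll} and the lower bound of $p$,
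\[
\nu[F]\ge\int_{\R^3\setminus\Sigma_{t,x}}|v-v_*|M\,dv_*-C(A_2+A_3)\delta\lv\ge\nu_0\lv .
\]
Since $|x(\tau)-x|\le(1+U)\lv\tau$, the damping factor along a characteristic times $e^{-\kappa|x(\tau)|}$ is at most $e^{-\nu_0\lv\tau/2}e^{-\kappa|x|}$. Moreover $b(x(\tau))\le\ep/|x_2-\tau v_2|$, and
\[
\int_0^\infty e^{-\nu_0\lv\tau/2}\lv\Big(\frac\ep{|x_2-\tau v_2|}\Big)^{1/4}d\tau\lesssim\delta\Big(\frac\lv{|v_2|}\Big)^{1/4}.
\]
Consequently, if $\cD h+\nu[F]h=S$ with zero data, then
\begin{equation}\label{tr}
|S|\le\big(a_1b^{1/4}\mu+a_2\ms\big)\lv e^{-\kappa|x|}\quad\Longrightarrow\quad |h|\lesssim(\delta a_1+a_2)\ms e^{-\kappa|x|}.
\end{equation}

\emph{Step 2: invariance of $\cA$.} The second part of Lemma \ref{geo} and \eqref{B1} give, on the sphere,
\begin{equation}\label{in}
\int_{\R^3}\lv(w\cdot n)_-|F-M|\,dv\lesssim(A_1+A_2+A_3)\delta .
\end{equation}
Since $c\le j[M]\le C$, we get $0\le j[F]\le C$ with $C$ independent of the $A_i$. Thus the boundary value in \eqref{sp} lies between $-M-A_3\delta\mu$ and $C\mu$. As the damping factor belongs to $(0,1]$, both bounds for $p'$ follow if $A_1$ is large.

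By Lemma \ref{geo}, \eqref{B1} and \eqref{B2}, the first two terms of $S_g$ are bounded by $CA_1^2b^{1/4}\mu\lv e^{-\kappa|x|}$. The other two are bounded by $CA_2(A_2+A_3)\delta^2\mu\lv e^{-\kappa|x|}$. So \eqref{tr} gives the bound for $g'$ if $A_2$ is large.

For \eqref{sq} we use Proposition \ref{crit}, whose norms are unaffected by the translation $x\mapsto x+e_1\int_0^tV$. We take $S_0=M^{-1/2}\cK g$ and $S_1=M^{-1/2}Q(q,q)$, which is orthogonal to the collision invariants. We have $|\cK g|\lesssim A_2\delta\lv\mu e^{-\kappa|x|}$. Minkowski's inequality, H\"older's inequality in $L^{3,\infty}$ and the identity $Q^+(\mu,\mu)=\mu\nu[\mu]$ give
\begin{equation}\label{bil}
\|\nu^{-1}M^{-1/2}Q(\sqrt Mf_1,\sqrt Mf_2)\|_{[L^\infty\cap L^{3/2,\infty}]}\lesssim\|f_1\|_X\|f_2\|_X .
\end{equation}
Hence $\|f'\|_X\lesssim A_2\delta+A_3^2\delta^2$, and the map sends $\cA$ into itself if $A_3$ is large. From now on the $A_i$ are fixed.

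\emph{Step 3: contraction.} Let bars denote differences between two triples, and set
\[
d_p:=\sup\frac{e^{\kappa|x|}|\bar p|}{\ms},\qquad d_g:=\sup\frac{e^{\kappa|x|}|\bar g|}{\ms},\qquad d_f:=\sup_t\|\bar f(t)\|_X .
\]
The set $\cA$ is complete for these distances. As above, $|\nu[\bar F]|\lesssim(b^{1/4}d_p+d_g+d_f)\lv$ and $|j[\bar F]|\lesssim\delta d_p+d_g+d_f$. The function $\bar p'$ has the source $-\nu[\bar F]p'$, where $|p'|\lesssim\mu e^{-\kappa|x|}$. In the source of $\bar g'$, each term either contains $p$ or $\bar p$ inside a collision integral, and so carries the factor $b^{1/4}\mu$, or contains a factor of size $\delta$. Therefore \eqref{tr}, \eqref{bil} and Proposition \ref{crit} yield
\[
d_p'\lesssim\delta d_p+d_g+d_f,\qquad d_g'\lesssim\delta(d_p+d_g+d_f),\qquad d_f'\lesssim d_g+\delta d_f .
\]
The map is a contraction for $\Lambda^{-1}d_p+\Lambda d_g+d_f$ if $\Lambda$ is large and $\delta$ is small. Its fixed point solves \eqref{sys}.

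\emph{Step 4: properties of $F$.} Along characteristics we have $\cD F+\nu[F]F=Q^+(F,F)$, where $|Q^+(F,F)|\lesssim\lv\mu$ by \eqref{B2}. The initial and boundary values lie between $0$ and $C\mu$, so $|F|\lesssim\mu$. Let $y(t)$ be the supremum of $e^{|v|^2/4}F_-$ up to time $t$. By \eqref{B2},
\[
Q^+(F,F)\ge-2Q^+(F_+,F_-)\ge-Cy(t)e^{-|v|^2/4}.
\]
Hence $y(t)\lesssim\int_0^ty\,d\tau$, and $F\ge0$. The remaining bounds in \eqref{g1} and \eqref{g2} follow from the definition of $\cA$, Lemma \ref{geo} and \eqref{B1}. Finally \eqref{g3} follows from \eqref{in}.
\end{proof}

By rotation, a solution with \eqref{g1} and \eqref{g2} exists for motion along any fixed axis.

\section{Weighted $L^1$ estimate}\label{S4}

In this section $V(t)\in\R^3$ is any vector satisfying \eqref{V}, and $w=v-V(t)$. Let $\ep\le r\le2\ep$. We consider the linear equation
\begin{equation}\label{lin}
\cD h=\cL_Gh+S\qquad\text{for }0<t<T,\ |x|>r,
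\end{equation}
where
\begin{equation}\label{G1}
0\le G\le Ae^{-|v|^2/3},\qquad \nu[G]\ge\nu_0\lv/2 .
\end{equation}
We assume that $h\in C([0,T];L^1_\loc)$, that $|h|e^{|v|^2/3}$ is bounded, and that $h$ has a strong trace. The source $S$ may be a measure on $\{|x|>r\}$, provided that its mollifications in $x$ are functions.

Let $W:=e^{a|v|^2}$ with $a\in\{1/8,1/5\}$. Let $\omega:=e^{\sigma t}\omega_0(x)$, where $|\nabla\log\omega_0|\le\beta$ and $\beta,\sigma\ge0$ are so small that $\sigma+\beta|w|\le\nu_0\lv/4$. We define
\begin{gather*}
H(t):=\iint\omega W|h|\,dx\,dv,\qquad N:=\int_0^T\!\!\iint\omega W\lv|h|\,dx\,dv\,dt,\qquad \cS:=\int\omega W\,d|S|,\\
O:=\int_0^T\!\!\int_{|x|=r}\!\int\omega W(w\cdot n)_-|h|\,dv\,dS\,dt,\qquad I:=\int_0^T\!\!\int_{|x|=r}\!\int\omega W(w\cdot n)_+|h|\,dv\,dS\,dt .
\end{gather*}
Thus $O$ measures what hits the ball and $I$ what leaves it. A subscript $\Psi$ means that a factor $\Psi(x,w)$ is inserted in the integrand. We write $N_\loc$ for the part of $N$ coming from $|x|\le\sqrt\ep$. When the boundary inequality
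\begin{equation}\label{bc}
|h|\le\cR|h|+k\qquad\text{for }|x|=r,\ w\cdot n>0
\end{equation}
holds, we let $\cB$ be the integral $I$ with $k$ in place of $|h|$.

\subsection{Basic inequality}

\begin{lemma}\label{kato}
Let $N+\cS<\infty$. If $\Psi(x,w)$ is Lipschitz, $0\le\Psi\le2$ and $w\cdot\nabla_x\Psi\le0$, then
\begin{multline}\label{K}
H_\Psi(T)+\frac{\nu_0}4N_\Psi+\int_0^T\!\!\iint\omega W|h|\,|w\cdot\nabla_x\Psi|+O_\Psi\\
\le H_\Psi(0)+\cS_\Psi+I_\Psi+\mathcal G_\Psi+\ep\|\nabla_w\Psi\|_{L^\infty}\int_0^TH\,dt,
\end{multline}
where $\mathcal G_\Psi:=\int_0^T\!\iint\omega W\Psi\,\{2Q^+(G,|h|)+G\nu[|h|]\}$.
\end{lemma}
\begin{proof}
Mollifying in $x$ and passing to the limit, we obtain
\[
\cD|h|+\nu[G]|h|\le2Q^+(G,|h|)+G\nu[|h|]+|S|
\]
in the sense of distributions in $\{|x|>r\}$. We test this with $\omega W\Psi(x,v-V(t))$, cut off near the sphere and at infinity. The strong trace gives the boundary terms. The derivatives of $\omega$ are absorbed by $\nu[G]$, and $|V'|\le\ep$ gives the last term.
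\end{proof}

By \eqref{B1} and \eqref{B3}, at each point $(t,x)$ we have
\begin{equation}\label{gain}
\int W\Psi\{2Q^+(G,|h|)+G\nu[|h|]\}\,dv\lesssim
\begin{cases}A\int W|h|\,dv&\text{in general},\\[2pt] A\ell\int W\lv|h|\,dv&\text{if $\Psi(x,\cdot)$ lives in a slab of width $\ell$.}\end{cases}
\end{equation}

We use three test functions besides the constant $1$. Let $\chi(s):=\min\{1,(2-s)_+\}$. Let $\alpha(x,w)$ be the infimum of the angle between $w$ and $y-x$ over $|y|\le r\cos\vt$, that is,
\[
\alpha(x,w)=\Big(\angle(w,-x)-\arcsin\frac{r\cos\vt}{|x|}\Big)_+ .
\]
We set
\[
\Psi_0:=\chi\Big(\frac{|w|}\vt\Big),\qquad \Psi_1:=\max\Big\{\Psi_0,\chi\Big(\frac\alpha\vt\Big)\Big\},\qquad \Psi_2:=1-\frac{x\cdot w}{\sqrt{|x|^2+\ep}\,\langle w\rangle}.
\]
For each $y$, the angle between $w$ and $y-x-sw$ is nondecreasing in $s$. Hence $w\cdot\nabla_x\Psi_1\le0$. The following properties are immediate for small $\ep$.
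\begin{enumerate}
\item[(a)] $|\nabla_w\Psi_0|,|\nabla_w\Psi_1|\le\vt^{-2}$, and $\Psi_0$ lives in a slab of width $C\vt$.
\item[(b)] On the sphere, $\Psi_1=1$ for $w\cdot n\le0$, and $\Psi_1=0$ for $w\cdot n\ge2\vt\langle w\rangle$.
\item[(c)] For $|x|\ge\sqrt\ep$, $\Psi_1\ne0$ implies $|w|\le2\vt$ or $\angle(w,-x)\le4\vt$. So $\Psi_1(x,\cdot)$ lives in a slab of width $C\vt$.
\item[(d)] $|\nabla_w\Psi_2|\lesssim1$ and $-w\cdot\nabla_x\Psi_2\ge\ep|w|^2(|x|^2+\ep)^{-3/2}\langle w\rangle^{-1}$. The last quantity is at least $c\lv/\vt$ for $|x|\le\sqrt\ep$ and $|w|\ge\vt$, because $\sqrt\ep=\vt^3$.
\end{enumerate}
By (b), we have $O_{\Psi_1}=O$, and \eqref{bc} implies
\begin{equation}\label{IO}
I\lesssim O+\cB,\qquad I_{\Psi_1}\lesssim\vt O+\cB_{\Psi_1}.
\end{equation}

\subsection{Estimate on a finite time interval}

\begin{lemma}\label{finite}
For small $\ep$, the function $F_V$ is the only solution of \eqref{P1}--\eqref{P2} with $F(0)=M$ and $0\le F\le C_T\mu$. Moreover, for $h=F_V-M$ and $\omega_0=e^{\beta x_1}$, the quantities $\sup_{[0,T]}H$ and $N$ are finite for every $T$.
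\end{lemma}
\begin{proof}
Let $h$ be either the difference between $F_V$ and another solution, or $F_V-M$. It solves \eqref{lin} with $S=0$, $h(0)=0$ and \eqref{G1} for some $A$. It satisfies \eqref{bc} with $k=0$ or $k=|\cR M-M|$, respectively. Take $\omega_0=\min\{e^{\beta x_1},le^{-\beta|x|}\}$ with $l\ge1$, so that $N<\infty$. We apply \eqref{K} with $\Psi_1$ and with $1$. Using \eqref{gain}, \eqref{IO} and $\ep\vt^{-2}\le1$, we find
\[
O\lesssim(A+1)\int_0^TH\,dt+\vt O+\cB,\qquad H(T)+N\lesssim A\int_0^TH\,dt+O+\cB .
\]
Gronwall's inequality gives $H(T)+N\le C(A,T)\cB$, uniformly in $l$. We let $l\to\infty$.
\end{proof}

\subsection{Completion of the weighted estimate}

We now use the supersonic condition. Fix $c_s<c''<c'$. Let $\beta>0$ be so small that Proposition \ref{semi} applies, and take $\omega_0=e^{\beta x_1}$ and $\sigma:=(c'-c'')\beta/2$. We call $G$ \emph{admissible} if it satisfies \eqref{G1} and
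\[
\int e^{|v|^2/4}|G-M|\,dv\le A\delta\qquad\text{for }|x|\ge\sqrt\ep,
\]
with a constant $A$ independent of $\ep$. The constants below may depend on $A$, $c'$ and $c''$.

\begin{proposition}\label{key}
Let $\ep$ be small, $V\cdot e_1\ge c'$, and let $G$ be admissible. If $h$ solves \eqref{lin} and $H(0)+N+\cS<\infty$, then
\begin{equation}\label{k1}
H(T)+N+O\lesssim H(0)+\cS+I .
\end{equation}
If \eqref{bc} holds in addition, then
\begin{align}
H(T)+N+O&\lesssim H(0)+\cS+\cB,\label{k2}\\
O+N_{\Psi_1}+N_\loc&\lesssim H(0)+\cS_{\Psi_1}+\cB_{\Psi_1}+\vt(\cS+\cB).\label{k3}
\end{align}
If all the functions are independent of $t$, the same estimates hold without the terms $H$, the factor $e^{\sigma t}$ and the time integrals.
\end{proposition}

\begin{proof}
We first estimate $h$ near the ball. Apply \eqref{K} with $\Psi_0$, $\Psi_2$ and $\Psi_1$ in turn. By \eqref{gain}, (a)--(d) and $\ep\vt^{-2}\le\vt$, we get
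\begin{align*}
N_{\Psi_0}&\lesssim H(0)+\cS_{\Psi_1}+I_{\Psi_1}+\vt N,\\
N_\loc&\lesssim N_{\Psi_0}+\vt\big(H(0)+\cS+I+N\big),\\
O+N_{\Psi_1}&\lesssim H(0)+\cS_{\Psi_1}+I_{\Psi_1}+\vt N+N_\loc .
\end{align*}
Therefore
\begin{equation}\label{near}
O+N_{\Psi_1}+N_\loc\lesssim H(0)+\cS_{\Psi_1}+I_{\Psi_1}+\vt(N+\cS+I).
\end{equation}

Next we extend $h$ and $S$ by zero to $|x|\le r$. In the whole space,
\[
\cD h-\cL h=\cL_{G-M}h+S+(w\cdot n)h\,dS|_{|x|=r}.
\]
By \eqref{B3} and admissibility, the total mass of the right hand side against $\omega W$ is at most $C(\delta N+N_\loc+\cS+I+O)$. In the variable $y=x+\int_0^tV$, the operator on the left is that of Proposition \ref{semi}. Since $V\cdot e_1\ge c'$, its solution operator from time $\tau$ to time $t$ has norm at most
\[
Ce^{c''\beta(t-\tau)}e^{-c'\beta(t-\tau)}=Ce^{-2\sigma(t-\tau)}
\]
in $L^1(e^{\beta x_1}W\,dx\,dv)$. We mollify in $x$, apply Duhamel's formula, and remove the mollification. This gives
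\[
\int_0^TH\,dt\lesssim H(0)+\delta N+N_\loc+\cS+I+O .
\]
On the other hand, \eqref{K} with $\Psi=1$ gives $H(T)+N\lesssim H(0)+\cS+I+\int_0^TH\,dt$. For small $\delta$ we conclude that
\begin{equation}\label{far}
H(T)+N\lesssim H(0)+\cS+I+O+N_\loc .
\end{equation}

Now \eqref{near} and \eqref{far} imply \eqref{k1}. Under \eqref{bc}, the bounds \eqref{IO} and \eqref{near} give
\[
O+N_{\Psi_1}+N_\loc\lesssim H(0)+\cS_{\Psi_1}+\cB_{\Psi_1}+\vt(N+\cS+\cB).
\]
Together with \eqref{far} and \eqref{IO}, this proves \eqref{k2} and then \eqref{k3}. In the stationary case we divide by $\int_0^Te^{\sigma t}dt$ and let $T\to\infty$.
\end{proof}

\section{Construction of stationary solutions}\label{S5}

Assume \eqref{super}, and fix $c_s<c''<c'<c_1<u_0$. In this section the velocity of the ball is a constant vector $u$ in
\[
\mathcal U:=\{u\in\R^3\,;\,|u|\le U,\ u\cdot e_1\ge c'\}.
\]
We follow the scheme of \cite{LSZ}. Since the contraction is uniform in the time shift, the intermediate time-periodic solutions used there are not needed.

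\subsection{Existence}

\begin{proposition}\label{stat}
Let $\ep$ be small and $u\in\mathcal U$. As $t\to\infty$, the solution $F_u(t)$ converges in $L^1(e^{\beta x_1}W)$ to a stationary solution $F^s_u$ of \eqref{P1}--\eqref{P2}, which satisfies \eqref{g1} and \eqref{g2}. For $h=F^s_u-M$ and $a=1/5$,
\begin{equation}\label{s1}
N\lesssim\ep^2,\qquad O+N_{\Psi_1}+N_\loc\lesssim\vt\ep^2 .
\end{equation}
\end{proposition}
\begin{proof}
The function $F_u-M$ solves \eqref{lin} with the admissible coefficient $G=(F_u+M)/2$ and $S=0$. It satisfies \eqref{bc} with $k\lesssim\mu$. By Lemma \ref{finite} and \eqref{k2}, its norm in $L^1(e^{\beta x_1}W)$ is at most $C\ep^2$ for all $t$.

For $T^*>0$, the difference $F_u(t+T^*)-F_u(t)$ solves \eqref{lin} and \eqref{bc} with an admissible $G$ and $S=k=0$. Hence \eqref{k2} gives
\[
\iint e^{\beta x_1}W|F_u(t+T^*)-F_u(t)|\,dx\,dv\lesssim\ep^2e^{-\sigma t},
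\]
uniformly in $T^*$. So the limit $F_u^s$ exists, and it inherits \eqref{g1} and \eqref{g2}. We pass to the limit in Green's formula for $F_u(\cdot+t)$, using dominated convergence in the interior and weak-$*$ convergence of the bounded traces. This shows that $F^s_u$ is a stationary solution.

Finally, $N<\infty$ for $h=F^s_u-M$, as \eqref{k2} for $F_u-M$ and Fatou's lemma show. We have $\cB\lesssim\ep^2$ and, by (b), $\cB_{\Psi_1}\lesssim\vt\ep^2$. Thus \eqref{s1} follows from the stationary form of \eqref{k2} and \eqref{k3}.
\end{proof}

We write $j_u:=j[F^s_u]$. For a scalar $u\in[c',U]$, identified with $ue_1$, we define the steady drag $D^s(u):=\DD(F^s_u,u)$. The weak convergence of the traces and \eqref{g3} give
\begin{equation}\label{s2}
|D^s(u)-\ep^2D_0(u)|\lesssim\ep^2\delta .
\end{equation}
If $R$ is a rotation and $u,Ru\in\mathcal U$, the uniqueness in Lemma \ref{finite} gives
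\begin{equation}\label{rot}
F^s_{Ru}(Rx,Rv)=F^s_u(x,v),\qquad j_{Ru}(Rx)=j_u(x).
\end{equation}

\subsection{Dependence on the velocity}

\begin{lemma}\label{dep}
If $u,\tilde u\in\mathcal U$ and $|u-\tilde u|\le\delta$, then
\begin{equation}\label{s3}
\int_{|x|=\ep}|j_u-j_{\tilde u}|\,dS\lesssim\ep^2|u-\tilde u|.
\end{equation}
For all scalars $u,\tilde u\in[c',U]$,
\begin{equation}\label{s4}
\big|D^s(u)-D^s(\tilde u)-\ep^2\big(D_0(u)-D_0(\tilde u)\big)\big|\lesssim\vt\ep^2|u-\tilde u| .
\end{equation}
\end{lemma}
\begin{proof}
We compare the two solutions at the same relative velocity, so that their shadows coincide. Set $F:=F^s_u$, $\tilde F(x,v):=F^s_{\tilde u}(x,v-u+\tilde u)$ and $\tilde M:=M(\cdot-u+\tilde u)$. By Galilean invariance, both $F$ and $\tilde F$ solve \eqref{P1}--\eqref{P2} with $w=v-u$. The coefficient $G:=(F+\tilde F)/2$ is admissible by \eqref{g1} and \eqref{g2}. Let
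\[
h_1:=F-M,\qquad h_2:=\tilde F-\tilde M,\qquad d:=M-\tilde M,\qquad h:=h_1-h_2 .
\]
Then $|d|\lesssim|u-\tilde u|\mu$. Since $\cL_{(M+\tilde M)/2}\,d=0$, we have
\[
w\cdot\nabla_xh=\cL_Gh+S,\qquad S:=\tfrac12\cL_d(h_1+h_2),
\]
and \eqref{bc} holds with $k=|\cR d-d|\lesssim|u-\tilde u|\mu$.

We take $a=1/8$. The bounds \eqref{s1} hold with this weight for both $h_1$ and $h_2$, because the weight with $a=1/5$ dominates the shifted one and $\Psi_1$ depends only on $(x,w)$. By \eqref{gain} and (c),
\[
\cS\lesssim\ep^2|u-\tilde u|,\qquad \cS_{\Psi_1}\lesssim|u-\tilde u|\sum_{i=1,2}\big(\vt N+N_\loc+N_{\Psi_1}\big)(h_i)\lesssim\vt\ep^2|u-\tilde u| .
\]
Also $\cB\lesssim\ep^2|u-\tilde u|$ and $\cB_{\Psi_1}\lesssim\vt\ep^2|u-\tilde u|$. Hence \eqref{k3} gives $O\lesssim\vt\ep^2|u-\tilde u|$ for $h$.

Now \eqref{s3} follows from $j_u-j_{\tilde u}=j[h]+j[d]$. For scalar velocities, the left hand side of \eqref{s4} equals $|\DD(h,u)|\lesssim O$. This proves \eqref{s4} for $|u-\tilde u|\le\delta$, and the general case follows by subdividing the interval.
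\end{proof}

\subsection{Spatial-derivative estimate}

\begin{lemma}\label{BV}
For a scalar $u\in[c_1,U]$, the derivative $\pd_{x_1}F^s_u$ is a measure on $\Omega\times\R^3$, and
\[
\int e^{\beta x_1}W\,d|\pd_{x_1}F^s_u|\lesssim\ep .
\]
\end{lemma}
\begin{proof}
By \eqref{rot} and \eqref{s3}, we have $\int|j_u(Rx)-j_u(x)|\,dS\lesssim\ep^2|R-{\rm Id}|$ for all rotations $R$ close to the identity. The generators of rotations satisfy $\sum_i|(e_i\times x)\cdot\nabla j|^2=\ep^2|\nabla_{\rm tan}j|^2$ on the sphere. Hence $j_u$ has total variation at most $C\ep$ there.

Fix $w\ne0$ and put $\hat w:=w/|w|$. For $z\perp w$ with $|z|<\ep$, let $J(z):=j_u\big(z+\sqrt{\ep^2-|z|^2}\,\hat w\big)$. For smooth $j_u$ one has $|\nabla J|\,dz\le|\nabla_{\rm tan}j_u|\,dS$. After regularizing $j_u$ by averaging over small rotations, we see that
\begin{equation}\label{J}
\text{the total variation of $J$ on }\{|z|<\ep\}\text{ is at most }C\ep .
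\end{equation}

Let $0<\rho\le\ep$, $y:=\rho e_1$ and $r:=\ep+\rho$. The function $h:=F^s_u(x+y,v)-F^s_u(x,v)$ solves the stationary equation \eqref{lin} in $|x|>r$ with an admissible $G$ and $S=0$. We estimate $I$. Parametrize the hemisphere $\{|x|=r,\ w\cdot n>0\}$ by the projection $z$ of $x$ onto $w^\perp$, so that $(w\cdot n)\,dS=|w|\,dz$. The annulus $\ep-\rho\le|z|<r$ has area $C\ep\rho$, and contributes at most $C\ep\rho$ to $I$.

If $|z|<\ep-\rho$, then $x\cdot\hat w\ge2\sqrt{\ep\rho}>\rho$. So the backward rays from $x$ and from $x+y$ both meet the ball. They do so after distances $l_1(z)$ and $l_2(z)$, covered inside the shell $\ep\le|x|\le\ep+2\rho$. By Fubini's theorem, $\int(l_1+l_2)\,dz$ is at most twice the volume of this shell, which is $O(\ep^2\rho)$. Since $|w\cdot\nabla_xF^s_u|\lesssim\lv\mu$,
\[
|w||h|\le|w|M_b(w)\,|J(z+y_\perp)-J(z)|+C\lv\mu\,(l_1+l_2),
\]
where $y_\perp$ is the projection of $y$. Using \eqref{J} and integrating in $z$ and $v$, we obtain $I\lesssim\ep\rho$. Now \eqref{k1} gives $N\lesssim\ep\rho$. We divide by $\rho$ and let $\rho\to0$.
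\end{proof}

\section{Motion of the ball}\label{S6}

\subsection{Time-global solvability}

\begin{proof}[Proof of Theorem \ref{th1}]
Let $\mathcal V$ be the set of functions on $[0,\infty)$ satisfying \eqref{V} and $V(0)=V_0$. It is convex, and compact for locally uniform convergence. For $V\in\mathcal V$ set $R_V:=\DD(F_V,V)-\ep^2D_0(V)$, and define $\tilde V$ by
\[
m\tilde V'=\ep^2\big(E-D_0(\tilde V)\big)-R_V,\qquad \tilde V(0)=V_0 .
\]
By \eqref{g3} and $D_0'\ge c$, we have $|\tilde V-V^0|\lesssim\delta$. Since $V^0$ stays between $V_0$ and $u_0$, it follows that $|\tilde V|\le U$ for small $\ep$. Also $|\tilde V'|\le C\ep^2/m\le\ep$ for large $m_0$. Thus $\tilde V\in\mathcal V$.

We check that $V\mapsto\tilde V$ is continuous. Let $V_l\to V$. Along a subsequence, $F_{V_l}$ and its trace converge weakly-$*$, since both are bounded by $C\mu$. In the rest frame of the gas, $F_{V_l}$ and $(\pd_t+v\cdot\nabla)F_{V_l}$ are bounded by $C\lv\mu$ on compact subsets of the limiting gas region. By the averaging lemma \cite{GLPS}, the averages $\int F_{V_l}\phi(v)\,dv$, $\phi\in C_c^\infty$, converge in $L^2_\loc$. The weak form of $Q(F,F)$ is the integral of $F(v)F(v_*)$ against a continuous function, which can be approximated by sums of tensor products. So $Q(F_{V_l},F_{V_l})$ converges weakly to the collision term of the limit, as in \cite{DL}.

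Passing to the limit in Green's formula and in the linear condition \eqref{P2}, we obtain a solution for the motion $V$, whose trace is the limit of the traces. By Lemma \ref{finite} it is $F_V$. Hence $R_{V_l}\to R_V$ weakly-$*$, and $\tilde V_l\to\tilde V$. The Schauder--Tychonoff theorem gives a fixed point, that is, a solution of \eqref{P}.

Conversely, every solution $(F,V)$ has $F=F_V$ by Lemma \ref{finite}, and hence $V=\tilde V$. The stated bounds follow.
\end{proof}

\subsection{Stability with exponential weight functions}

\begin{proof}[Proof of Theorem \ref{th2}]
By \eqref{s2} and \eqref{s4}, the function $D^s$ is Lipschitz and strictly increasing on $[c_1,U]$. It takes the value $\ep^2E$ at exactly one point $V_\infty$, and $|V_\infty-u_0|\lesssim\delta$. We set $F^s:=F^s_{V_\infty}$.

Let $(F,V)$ be a solution. By Theorem \ref{th1} there is $T_0$ such that $|V(t)-u_0|\lesssim\delta$, and in particular $V(t)\ge c_1$, for $t\ge T_0$. Below, $C_0$ denotes constants that may depend on $\ep$, $m$ and $T_0$.

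\emph{Step 1: comparison with a stationary solution.} Fix $u\in[c_1,U]$, and let $h:=F-F^s_u$ and $a=1/8$. For $t\ge T_0$, the function $h$ solves \eqref{lin} with the admissible coefficient $G=(F+F^s_u)/2$ and
\[
S=(V(t)-u)\,\pd_{x_1}F^s_u .
\]
It has a strong trace, because $F$ and $F^s_u$ do. Let $\cR_V$ and $\cR_u$ be the reflection operators for the two velocities. Then \eqref{bc} holds with
\[
k=|\cR_VF^s_u-\cR_uF^s_u|+|\cR_uF^s_u-F^s_u| .
\]
The first term is at most $C|V-u|\mu$. The second is at most $C\mu$, and it vanishes unless $(v-Ve_1)\cdot n\le|V-u|$. So the integrand of $\cB$ in time is at most $C\ep^2e^{\sigma t}|V-u|$.

By Lemma \ref{finite} and \eqref{s1}, $H(T_0)\le C_0$ uniformly in $u$, and $N$ is finite on bounded intervals. Therefore \eqref{k2} on $[T_0,t]$ and Lemma \ref{BV} give
\begin{equation}\label{f1}
H(t)+\int_{T_0}^te^{\sigma\tau}|\DD(h(\tau),V(\tau))|\,d\tau\le C_0+C\ep\int_{T_0}^te^{\sigma\tau}|V(\tau)-u|\,d\tau .
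\end{equation}

\emph{Step 2: the memory term.} Let $R(\tau):=\DD(F(\tau),V(\tau))-D^s(V(\tau))$. By \eqref{s4} and the Lipschitz dependence of \eqref{drag} on the velocity,
\[
|R(\tau)|\le|\DD(h(\tau),V(\tau))|+C\ep^2|V(\tau)-u| .
\]
For each $t\ge T_0$ we choose $u=V(t)$ in \eqref{f1}. Since $|V(\tau)-V(t)|\le\int_\tau^t|V'|\,ds$, Fubini's theorem yields
\begin{equation}\label{f2}
\int_{T_0}^te^{-\sigma(t-\tau)}|R(\tau)|\,d\tau\le C_0e^{-\sigma t}+C\ep\int_{T_0}^te^{-\sigma(t-\tau)}|V'(\tau)|\,d\tau .
\end{equation}

\emph{Step 3: decay.} Let $\bar V:=V-V_\infty$. By \eqref{drag} and \eqref{s4}, for $t\ge T_0$,
\begin{equation}\label{f3}
m\bar V'+\gamma(t)\bar V=-R,\qquad \gamma(t)=\ep^2\big(D_0'(u_0)+O(\vt)\big).
\end{equation}
For small $\ep$ we have $\gamma-m\lambda\ge c\ep^2$, and $\lambda\le C\ep/m_0\le\sigma/2$. For $l\ge T_0$ we introduce the integrable weights $\phi_l(t):=e^{\lambda(l-|t-l|)}$, which increase to $e^{\lambda t}$ as $l\to\infty$. We write $\|\cdot\|_l$ for the norm of $L^1((T_0,\infty),\phi_l\,dt)$. This norm is finite for the bounded functions $\bar V$, $V'$ and $R$.

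Since $|\phi_l'|\le\lambda\phi_l$, the integral $\int_\tau^\infty\phi_l(t)e^{-\sigma(t-\tau)}dt$ lies between $\phi_l(\tau)/(\sigma+\lambda)$ and $\phi_l(\tau)/(\sigma-\lambda)$. Multiplying \eqref{f2} by $\phi_l$ and integrating, we get
\[
\|R\|_l\le C_0+C\ep\|V'\|_l .
\]
Multiplying \eqref{f3} by $\phi_l\operatorname{sgn}\bar V$ gives $c\ep^2\|\bar V\|_l\le C_0+\|R\|_l$. Using \eqref{f3} once more,
\[
m\|V'\|_l\le C_0+C\|R\|_l\le C_0+C\ep\|V'\|_l .
\]
As $m\ge m_0\ep$, the last term is absorbed if $m_0$ is large. Letting $l\to\infty$, we conclude that $e^{\lambda t}(|V'|+|\bar V|)$ is integrable. Hence
\[
|\bar V(t)|\le\int_t^\infty|V'|\,d\tau\le C_0e^{-\lambda t}.
\]
Finally, \eqref{f1} with $u=V_\infty$ gives $e^{-\sigma t}H(t)\le C_0e^{-\lambda t}$. Together with Lemma \ref{finite} on $[0,T_0]$, this is \eqref{main}.
\end{proof}

\appendix

\section{The linearized equation in the whole space}\label{SA}

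Let $Lf:=-M^{-1/2}\cL(\sqrt Mf)=\nu f-Kf$, and let $P$ be the orthogonal projection of $L^2_v$ onto $\ker L=\operatorname{span}\{1,v,|v|^2\}\sqrt M$. Fix $0<\theta<1/4$ and set $\ww:=e^{\theta|v|^2}$. We use the following classical facts for hard spheres; see \cite[Chapter 3]{Gl}, \cite[Lemma 3]{Gu} and \cite{Ka}.
\begin{enumerate}
\item[(L1)] $\nu\sim\lv$ and $\langle Lf,f\rangle\ge c\|\nu^{1/2}(1-P)f\|^2$. For $|\zeta|=1$, the eigenvalues of $P(v\cdot\zeta)P$ are $0$ and $\pm c_s$.
\item[(L2)] $K$ has a symmetric kernel $k(v,\eta)$. The norms of $k(v,\cdot)$ in $L^2$ and $L^{6/5}$ are bounded uniformly in $v$, and $\int|k(v,\eta)|\ww(v)\ww(\eta)^{-1}d\eta\lesssim\lv^{-1}$.
\item[(L3)] $\|e^{-t(iv\cdot\xi+L)}\|_{L^2_v\to L^2_v}\le Ce^{-c\rho(\xi)t}$, where $\rho(\xi):=|\xi|^2/(1+|\xi|^2)$.
\end{enumerate}
For a translation invariant Banach function space $Z$ on $\R^3_x$, we set $\|f\|_{[Z]}:=\sup_v\ww(v)\|f(\cdot,v)\|_Z$. Here $L^\infty$ carries the supremum over all points. The equation
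\begin{equation}\label{whole}
(\pd_t+v\cdot\nabla_x+L)f=S,\qquad f(0)=f_0,
\end{equation}
is equivalent to $f=f^{(0)}+\mathcal TKf$. Here $\mathcal T$ is the Duhamel operator of $\pd_t+v\cdot\nabla_x+\nu$, and $f^{(0)}:=e^{-\nu t}f_0(x-tv,v)+\mathcal TS$. Since $K$ is bounded, the Neumann series converges on bounded time intervals in each space used below. We write $\varphi(t,x):=\|f(t,x,\cdot)\|_{L^2_v}$.

The first lemma is a version of the $L^2$--$L^\infty$ argument of Guo \cite{Gu}.

\begin{lemma}\label{boot}
Let $\omega(t,x)>0$ satisfy $\omega(t,x)\le e^{\nu_0\lv\tau}\omega(t-\tau,x-\tau v)$ for $0\le\tau\le t$. With suprema taken over $0\le t\le T$,
\[
\sup\|\omega f\|_{[Z]}\lesssim\|\omega(0)f_0\|_{[Z]}+\sup\|\omega\nu^{-1}S\|_{[Z]}+\sup\|\omega\varphi\|_{Z'} .
\]
Here $Z'=Z$, and for $Z=L^\infty$ one may take $Z'=L^6$.
\end{lemma}
\begin{proof}
Since $\nu\ge3\nu_0\lv$, the first two terms on the right bound $\omega f^{(0)}$. We may assume that they are finite, and then so is the left hand side. By (L2), for $\Lambda\ge1$,
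\[
\|\omega Kf\|_{[Z]}\le C\Lambda^{-1}\|\omega f\|_{[Z]}+e^{\theta\Lambda^2}\sup_v\|\omega Kf(\cdot,v)\|_Z .
\]
We absorb the first term by fixing $\Lambda$ large. The bound $|Kf|\lesssim\varphi$ then proves the case $Z'=Z$. For $Z=L^\infty$ we write $Kf=Kf^{(0)}+K\mathcal TKf$. By H\"older's inequality,
\[
\omega|K\mathcal TKf|\lesssim\int_0^te^{-\nu_0\tau}\!\int|k(v,\eta)|\,(\omega\varphi)(t-\tau,x-\tau\eta)\,d\eta\,d\tau\lesssim\sup\|\omega\varphi\|_{L^6}\int_0^\infty\frac{e^{-\nu_0\tau}}{\sqrt\tau}\,d\tau .\qedhere
\]
\end{proof}

\begin{proposition}\label{crit}
Let $f_0=0$ and $S=S_0+S_1$ with $PS_1=0$. Then
\[
\sup_{t\ge0}\|f\|_{[L^\infty\cap L^{3,\infty}]}\lesssim\mathcal N:=\sup_{t\ge0}\Big(\|\nu^{-1}S_0\|_{[L^1\cap L^\infty]}+\|\nu^{-1}S_1\|_{[L^\infty\cap L^{3/2,\infty}]}\Big).
\]
\end{proposition}
\begin{proof}
The sources are bounded in $L^2_{x,v}$, so we may take the Fourier transform in $x$. Let $\psi(t):=e^{-t(-iv\cdot\xi+L)}\psi_0$ be a solution of the adjoint problem. Its energy identity, (L1) and (L3) give
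\[
\int_t^\infty\|(1-P)\psi\|^2d\tau\lesssim\|\psi(t)\|^2\lesssim e^{-2c\rho t}\|\psi_0\|^2 .
\]
Summing over intervals of length $1/\rho$, we get $\int_0^\infty e^{c\rho\tau}\|(1-P)\psi\|^2d\tau\lesssim\|\psi_0\|^2$. By duality for $S_1$ and (L3) for $S_0$,
\begin{equation}\label{F}
\|\hat f(t,\xi)\|_{L^2_v}^2\lesssim\int_0^te^{-c\rho(t-\tau)}\big(\rho^{-1}\|\hat S_0\|_{L^2_v}^2+\|\hat S_1\|_{L^2_v}^2\big)\,d\tau .
\end{equation}
Let $f_l$, $l\le0$, be the part of $f$ with frequencies $2^{l-1}\le|\xi|<2^l$, and let $f_+$ be the part with $|\xi|\ge1$. Young's inequality, including its weak-type form, gives
\[
\|\hat S_0\|_{L^2(|\xi|\le2^l)}\lesssim2^{3l/2}\mathcal N,\qquad \|\hat S_1\|_{L^2(|\xi|\le2^l)}\lesssim2^{l/2}\mathcal N,
\]
where the norms include $L^2_v$. Hence \eqref{F} and Bernstein's inequality yield
\[
\|f_+\|_{L^2_{x,v}}\lesssim\mathcal N,\qquad \|f_l\|_{L^2_{x,v}}\lesssim2^{-l/2}\mathcal N,\qquad \|f_l\|_{L^\infty_xL^2_v}\lesssim2^l\mathcal N .
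\]
Let $\varphi_-:=\sum_{l\le0}\|f_l\|_{L^2_v}$, so that $\varphi_-\lesssim\mathcal N$. Splitting the sum at $l=l_0\le0$ and using Chebyshev's inequality, we get $|\{\varphi_->C2^{l_0}\mathcal N\}|\lesssim2^{-3l_0}$. Thus $\|\varphi_-\|_{L^{3,\infty}\cap L^6}\lesssim\mathcal N$.

The function $\varphi_+:=\|f_+\|_{L^2_v}$ satisfies $\varphi_+\le\varphi+\varphi_-$ and $\varphi\le\varphi_++\varphi_-$. Interpolating $\varphi_+$ between $L^2$ and $L^\infty$, we obtain for every $s>0$
\[
\|\varphi\|_{L^{3,\infty}\cap L^6}\le s\|f\|_{[L^\infty]}+C(s)\mathcal N .
\]
We conclude by Lemma \ref{boot} with $\omega=1$, first for $Z=L^\infty$ and then for $Z=L^{3,\infty}$.
\end{proof}

The next estimate says that, measured with a mild exponential weight, disturbances travel no faster than sound. Its $L^2$ form is the estimate of \cite{UYY}.

\begin{proposition}\label{semi}
Let $c''>c_s$ and $0<a<1/4$. For every sufficiently small $\beta>0$, the solution of $(\pd_t+v\cdot\nabla_x-\cL)h=0$ in $\R^3$ satisfies
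\[
\iint e^{\beta x_1+a|v|^2}|h(t)|\,dx\,dv\le C(\beta)e^{c''\beta t}\iint e^{\beta x_1+a|v|^2}|h(0)|\,dx\,dv .
\]
\end{proposition}
\begin{proof}
Let $\theta=1/4-a$. Since $K$ is symmetric, duality and the reflection $x\mapsto-x$ reduce the claim to the bound
\begin{equation}\label{dual}
\|e^{\beta x_1}f(t)\|_{[L^\infty]}\le C(\beta)e^{c''\beta t}\|e^{\beta x_1}f_0\|_{[L^\infty]}
\end{equation}
for \eqref{whole} with $S=0$. Choose $s>0$ with $(1+s)c_s<c''$. For $x_0\in\R^3$, set
\[
\omega:=\exp\big(-c''\beta t+\beta x_1-s\beta|x-x_0|\big),\qquad \zeta:=\nabla_x\log\omega,\qquad |\zeta|\le(1+s)\beta .
\]
Decomposing $f=Pf+(1-P)f$ and using (L1), we have for small $\beta$
\[
\langle(L-v\cdot\zeta)f,f\rangle\ge-(c_s|\zeta|+C|\zeta|^2)\|f\|_{L^2_v}^2\ge-c''\beta\|f\|_{L^2_v}^2 .
\]
The function $\omega f$ solves $(\pd_t+v\cdot\nabla_x+L-v\cdot\zeta+c''\beta)(\omega f)=0$. Hence
\[
\|\omega\varphi(t)\|_{L^2}\le\|\omega(0)f_0\|_{L^2_{x,v}}\le C(\beta)\|e^{\beta x_1}f_0\|_{[L^\infty]} .
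\]
We apply Lemma \ref{boot} with $Z=L^\infty$, and interpolate $L^6$ between $L^2$ and $L^\infty$. This gives the same bound for $\|\omega f(t)\|_{[L^\infty]}$. Evaluating at $x=x_0$ proves \eqref{dual}.
\end{proof}

\section{Basic inequalities}\label{SB}

\begin{lemma}\label{coll}
Let $\Pi$ be a slab of width $\ell$, and let $W=e^{a|v|^2}$ with $a>0$. For $s>0$ and nonnegative functions $G$, $h$,
\begin{gather}
\int_\Pi e^{-s|v|^2}dv\le C(s)\ell,\qquad \int_\Pi e^{|v|^2/3}\ms\,dv\lesssim\ell^{1/2},\label{B1}\\
Q^+(1_\Pi\ms,\ms)\lesssim\ell^{1/4}\lv\mu,\qquad Q^+(\mu,e^{-|v|^2/4})\lesssim e^{-|v|^2/4},\label{B2}\\
\int WQ^+(G,h)\,dv\le C(a)\int WG\int Wh,\qquad \int_\Pi WQ^+(G,h)\,dv\lesssim\ell\int\lv WG\int\lv Wh .\label{B3}
\end{gather}
\end{lemma}
\begin{proof}
The set $\Pi\cap\{\lv\le2^l\}$ has measure at most $C\ell2^{3l}$. This gives the first bound in \eqref{B1}, and the second follows by Schwarz's inequality.

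Let $\mathbb E$ denote the average over $\sigma\in\mathbb S^2$. By Archimedes' theorem, for a unit vector $\zeta$, each of $v'\cdot\zeta$ and $v_*'\cdot\zeta$ is uniformly distributed on an interval of length $|v-v_*|$. Since $\langle v'\rangle\le\lv\langle v_*\rangle$, we get
\begin{equation}\label{arch}
|v-v_*|\,\mathbb E\,1_\Pi(v')\le2\ell\lv\langle v_*\rangle,\qquad |v-v_*|\,\mathbb E\,e^{-s|v'|^2}\le\sqrt{\pi/s},
\end{equation}
and the same bounds hold for $v_*'$.

For fixed $v$, consider the measure $\lv^{-1}|v-v_*|\mu(v_*)\,d\sigma\,dv_*$, whose total mass is bounded. By \eqref{arch}, it gives mass at most $C\ell$ to $\{v'\in\Pi\}$. Applying this to the slabs $\{|v_2|\le\ell\lv\}$, we see that $\ms/\mu$, evaluated at $v'$ or at $v_*'$, is bounded in $L^{8/3}$ of this measure. Since $\mu(v')\mu(v_*')=\mu(v)\mu(v_*)$, H\"older's inequality with the exponents $4$, $8/3$, $8/3$ proves the first bound in \eqref{B2}. The second follows from \eqref{arch} and the identity $\mu(v')e^{-|v_*'|^2/4}=e^{-(|v|^2+|v_*|^2)/4}e^{-|v'|^2/8}$.

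Finally, for $\Phi\ge0$ we have $\int\Phi\,Q^+(G,h)\,dv=\iint|v-v_*|G(v_*)h(v)\,\mathbb E\,\Phi(v')\,dv\,dv_*$. Moreover $W(v')=W(v)W(v_*)e^{-a|v_*'|^2}$. So \eqref{B3} follows from \eqref{arch}.
\end{proof}

\end{document}
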